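\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\mS}{\mathbb S}
\newcommand{\by}{\mathbf y}
\newcommand{\bn}{\mathbf n}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\wn}{\widetilde\nabla}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[Spacelike CMC foliations of black hole spacetimes]{Spacelike CMC foliations of black hole spacetimes: global existence and final state}
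\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tam constructed spacelike surfaces of constant mean curvature $H>0$ near the null infinity of the Schwarzschild spacetime, meeting it at a given cut. We determine what happens to such surfaces in a dynamical black hole spacetime when the cut moves to the infinite future. We assume the timelike convergence condition, an interior barrier of crushing type, and that the spacetime settles down to a subextremal Kerr solution. No symmetry, smallness or rate of decay is assumed. Then a hyperboloidal CMC initial surface is the first leaf of a unique CMC foliation which exists for all retarded times $\sigma$, has uniformly bounded geometry, and covers the exterior and the event horizon. The leaves avoid the singularity and converge to a complete CMC surface inside the black hole. On compact sets the lapse satisfies
$$
N=e^{-(\kappa+o(1))\sigma},
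$$
where $\kappa>0$ is determined by $H$ and the final Kerr parameters. Translated back in time, the leaves converge to a CMC trumpet of the Kerr spacetime, whose existence and uniqueness we also prove. The main tool is a gradient estimate based on the red-shift.
\end{abstract}

\maketitle

\section{Introduction}\label{s-intro}

Tam \cite{Tam} obtained the following local counterpart of a theorem of Treibergs \cite{Treibergs}. For any smooth function $f$ on $\mS^2$ and any $H>0$, the Schwarzschild spacetime contains a spacelike surface of constant mean curvature (CMC) $H$, defined for large $r$, which meets the future null infinity $\cI^+$ at the cut given by $f$.

Such surfaces are wanted as level sets of a time coordinate for a radiating system \cite{SY,ES,MR}. The basic question is therefore what becomes of them when the cut is moved along $\cI^+$. For a black hole, the expected answer goes back to Smarr and York \cite{SY} and to Eardley and Smarr \cite{ES}. The surfaces should exist for all time and sweep out the exterior. Inside the black hole they should stop short of the singularity and accumulate on a limit surface, while the lapse dies out exponentially. Seen from outside, they should approach a fixed surface with an infinitely long cylindrical end, now called a trumpet \cite{Hannam}. We prove these statements for spacetimes which settle down to a Kerr black hole.

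Let $|a|<m$, let $r_-<r_+$ be the zeros of $\Delta=r^2-2mr+a^2$, and let $\rho^2=r^2+a^2\cos^2\theta$. In ingoing coordinates $(v,r,\by)$, with $\by=(\theta,\varphi)\in\mS^2$, the Kerr spacetime is $\cK=\{r>r_-\}$, and its metric $g_K$ is given on covectors by
\be\label{e-Kerr}
\begin{gathered}
\rho^2g_K^{-1}(p,p)=\Delta p_r^2+2Pp_r+Q,\\
P=(r^2+a^2)p_v+ap_\varphi,\qquad Q=p_\theta^2+\Big(a\sin\theta\,p_v+\frac{p_\varphi}{\sin\theta}\Big)^2 .
\end{gathered}
\ee
Let $\xi=\p_v$ be the stationary Killing field. The retarded time is $u_0=v-2r_*$, where $dr_*/dr=(r^2+a^2)/\Delta$. A smooth function $f$ on $\mS^2$ defines the cuts $\cC_\sigma=\{u_0=f(\by)+\sigma\}$ of $\cI^+$. In \S\ref{s-prelim} we fix a time function $\tau$ with $\xi\tau=1$, whose level sets cross the horizon and meet $\cI^+$ at these cuts. Let $T$ be their future unit normal and let $\Theta=g_K+2T^\flat\otimes T^\flat$. The \emph{tilt factor} of a spacelike hypersurface with future unit normal $\bn$ is $\nu=-\la T,\bn\ra$.

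Fix $H>0$. By a \emph{CMC surface} we mean a smooth connected spacelike hypersurface without boundary, closed as a subset, with $\frac13\operatorname{div}\bn=H$. A \emph{cylinder} is a CMC surface in $\{m\le r\le r_+\}\subset\cK$ with bounded tilt factor. A \emph{trumpet} is a CMC surface in $\{r\ge m\}\subset\cK$ with bounded tilt factor, whose part with $r$ large is a graph $\tau=O(r^{-1})$ over $(r,\by)$. Our first result describes the final state.

\begin{thm}\label{t-Kerr}
Let $|a|<m$, $H>0$ and $f\in C^\infty(\mS^2)$.
\begin{enumerate}
\item[(i)] There is exactly one cylinder $Z$. It has the form $r=r_Z(\theta)$ with $r_Z<r_+$.
\item[(ii)] There is exactly one trumpet $\Gamma$. It is a complete graph $r=r(v,\by)$ over $\R\times\mS^2$, and it converges smoothly to $Z$ as $v\to-\infty$. Its translates $\Gamma_\sigma$ by the flow of $\xi$ foliate $\{r>r_Z\}$.
\end{enumerate}
\end{thm}

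A \emph{Kerr end} of a spacetime $(M,g)$ is a closed subset $\cE$, identified by a diffeomorphism respecting the time orientation with
$$
\{r\ge r_1,\ \tau\ge-1,\ r+\tau\ge R\}\subset\cK,\qquad r_-<r_1<m,
$$
such that $\xi$ is timelike for $g$ when $r$ is large, and
\be\label{e-decay}
|\nabla_K^k\mathcal L_\xi^j(g-g_K)|_\Theta\to0\quad\text{as } r+\tau\to\infty,\quad\text{for all } j,k\ge0 .
\ee
A CMC surface in $M$ \emph{meets $\cI^+$ at time $\sigma$} if, outside a compact set, it consists of one graph $\tau=w(r,\by)$, $r$ large, in each end, and $w\to\sigma$ uniformly as $r\to\infty$. It is \emph{admissible} if moreover it is acausal, $w-\sigma=O(r^{-1})$, and its tilt factor is bounded. Our hypotheses are:

\begin{enumerate}
\item[(H1)] $(M,g)$ is a smooth globally hyperbolic spacetime with $\Ric\ge0$ on timelike vectors. It has finitely many disjoint Kerr ends, each with its own $m,a,f$.
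\item[(H2)] $\Sigma_0$ is an admissible CMC surface meeting $\cI^+$ at time $0$, and $J^+(\Sigma_0)=D^+(\Sigma_0)$.
\item[(H3)] There is a closed achronal spacelike hypersurface $B\subset I^+(\Sigma_0)$ without boundary, of mean curvature less than $H$, which equals $\{r=m\}$ in each end. The region $\Omega=J^+(\Sigma_0)\setminus I^+(B)$ lies in the union of the ends and a compact set.
\end{enumerate}

\begin{thm}\label{t-main}
Assume {\rm(H1)--(H3)}.
\begin{enumerate}
\item[(i)] For each $\sigma>0$ there is exactly one acausal CMC surface $\Sigma_\sigma$ meeting $\cI^+$ at time $\sigma$. The surfaces $\Sigma_\sigma$, $\sigma\ge0$, are complete and form a smooth foliation of a subset of $\Omega$. Their tilt factors, and all covariant derivatives of their second fundamental forms, are bounded independently of $\sigma$. In each end, uniformly in $\sigma$ as $r\to\infty$,
\be\label{e-expansion}
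u_0=f+\sigma+\frac1{2r}\big(H^{-2}+|\wn f+a\p_\varphi|^2_{\mS^2}\big)+o(r^{-1})\quad\text{on }\Sigma_\sigma .
\ee
\item[(ii)] In each end there is $\tau_*$ such that every $\Sigma_\sigma\cap\{\tau\ge\tau_*\}$ is the normal graph of a function $\phi_\sigma$ over a part of the trumpet $\Gamma_\sigma$. As $\tau\to\infty$, $\phi_\sigma$ and all its derivatives tend to zero uniformly in $\sigma$. If $g-g_K$ and its first derivatives are $O(\tau^{-p})$, $p>0$, then $\phi_\sigma=O(\tau^{-p})$ uniformly in $\sigma$.
\item[(iii)] As $\sigma\to\infty$, $\Sigma_\sigma$ converges smoothly on compact sets to a complete CMC surface $\Sigma_\infty\subset\Omega$, whose ends are asymptotic to the cylinders $Z$. The foliation covers exactly $J^+(\Sigma_0)\setminus J^+(\Sigma_\infty)$. This set contains all points of $J^+(\Sigma_0)$ in the exterior or on the event horizon.
\item[(iv)] For each end there is a unique $\kappa(m,a,H)>0$ such that the equation $\Delta_ZN=|A|^2N$ has a positive solution $e^{\kappa v}\psi(\by)$ on $Z$, where $A$ is the second fundamental form. Let $\kappa$ be the least of these numbers. Then on each compact subset of $M$ the lapse of the foliation satisfies $N=e^{-(\kappa+o(1))\sigma}$ as $\sigma\to\infty$.
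\end{enumerate}
\end{thm}

Here $\wn$ is the gradient on $\mS^2$. The exterior is the set of points from which a future causal curve goes to $r=\infty$ in an end, and the event horizon is its boundary.

Theorem \ref{t-main} is conditional in two respects. First, we assume that the spacetime settles down. Convergence to Kerr is known for small perturbations \cite{KS,Hintz,Szeftel}, but we do not carry out the changes of gauge needed to put those results in the form \eqref{e-decay}. Second, we assume the barrier $B$, which is a form of the crushing condition of \cite{ES}. Since $\{r=m\}$ has negative mean curvature in $\cK$, the inequality in (H3) concerns only a compact part of $B$. Beyond $B$ there may be singularities or Cauchy horizons of any kind. The cases $H=0$ and $|a|=m$ are not treated.

The earlier results on the long time behavior that we know of are spherically symmetric. Brill, Cavallo and Isenberg \cite{BCI} and Lee and Lee \cite{LL} described the symmetric CMC surfaces of the Schwarzschild spacetime. The collapse of the lapse there was computed by Beig and \'O Murchadha \cite{BM} for $H=0$, and by Malec and \'O Murchadha \cite{MM} for $H\ne0$. Without symmetry, Andersson and Iriondo \cite{AI} constructed complete CMC surfaces with constant cuts in asymptotically Schwarzschild spacetimes satisfying a uniform interior condition. Li, Shi and Tam \cite{LST} and Tam \cite{Tam} studied general cuts near $\cI^+$; for $a=0$ the coefficient in \eqref{e-expansion} is theirs. In the Kerr spacetime, Schinkel, Panosso Macedo and Ansorg \cite{SMA} computed CMC surfaces numerically outside the horizon, and Dennison, Baumgarte and Montero \cite{DBM} found explicit trumpets which are not CMC.

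The main difficulty is a bound for the tilt factor which is uniform in $\sigma$. Bartnik's estimate \cite{B84,B88} depends on the oscillation of a time function along the surface. But the leaves become arbitrarily long, and a priori they might cling to the event horizon or to the past light cone of their cut. We refine Bartnik's argument and show that the tilt is controlled by any timelike vector field $X$ for which $(-\la X,\gamma'\ra)^{1/2}$ is strictly convex along null geodesics $\gamma$. Near the horizon such a field exists because of the red-shift. The idea of encoding the red-shift in a vector field comes from the work of Dafermos and Rodnianski on the wave equation \cite{DR}.

One may ask what remains if nothing is known about the rest of the spacetime. Theorem \ref{t-Kerr} alone gives the following.

\begin{cor}\label{c-local}
In a Kerr end of any spacetime, there are $\tau_1$ and $\delta>0$ such that $\{\tau\ge\tau_1,\ r\ge r_+-\delta\}$ is covered by a foliation with leaves of mean curvature $H$, whose leaf with parameter $\sigma>\tau_1$ meets $\cI^+$ at $\cC_\sigma$.
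\end{cor}

The paper is arranged as follows. In \S\ref{s-prelim} we describe null infinity and collect some standard tools. The uniform estimates are proved in \S\ref{s-est}. In \S\ref{s-cmc} we prove Theorem \ref{t-Kerr}, Theorem \ref{t-main}(i) and Corollary \ref{c-local}. The remaining parts of Theorem \ref{t-main} are proved in \S\ref{s-late}.

\section{Null infinity and Kerr ends}\label{s-prelim}

\subsection{Null infinity and a time function}
Let $s=r^{-1}$. In the coordinates $(u_0,s,\by)$, the right side of \eqref{e-Kerr} is
$$
s^4\Delta p_s^2+2(1+a^2s^2)p_{u_0}p_s-2as^2p_\varphi p_s-\frac{4a(r^2+a^2)}{\Delta}p_{u_0}p_\varphi+Q .
$$
Hence $\bar g=s^2g_K$ is smooth up to $\cI^+=\{s=0\}$, where its inverse is $2p_{u_0}p_s+|p_\by-ap_{u_0}\p_\varphi^\flat|^2_{\mS^2}$. Put
$$
u=u_0-f-\frac s2|\wn f+a\p_\varphi|^2_{\mS^2}.
$$
Then on $\cI^+$,
\be\label{e-scri}
\bar g^{-1}(du,du)=\bar g^{-1}(ds,ds)=0,\qquad \bar g^{-1}(du,ds)=1 .
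\ee
So $u-s$ has timelike gradient on $\{r\ge r_0\}$ for some $r_0>3m$. The function $t=v-r-c_0$ has timelike gradient everywhere, because $\rho^2\la\nabla t,\nabla t\ra=-\rho^2-2mr$. Choose the constant $c_0$ so that $t<u-s-1$ at $r=r_0$. Let $\tau=t$ for $r\le r_0$, and let $\tau$ be a regularized minimum of $t$ and $u-s$ for $r\ge r_0$. Then $\tau$ has timelike gradient, $\xi\tau=1$ and $\tau\le t$. As $r\to\infty$ we have $t-u\to\infty$, so $\tau=u-s$ for large $r$.

\vskip.2cm
{\it Convention}: Norms of spacetime tensors and balls are taken with respect to $\Theta$. Norms of tensors on a hypersurface, such as $|A|$, are taken in its induced metric. We write $F_1\asymp F_2$ if the ratio is bounded above and below by positive constants.
\vskip.2cm

The metric $s^2\Theta$ is smooth up to $s=0$. So on $\{r\ge r_1\}$, $\Theta$ has bounded geometry, $T$ and the curvature of $g_K$ are bounded with all derivatives, and
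\be\label{e-sizes}
|d\tau|\le Cs,\qquad |d\log s|\le C,\qquad |\xi|\asymp r .
\ee

\begin{lma}\label{l-model}
Let $z=2r(u-\sigma)$. Around points with $z$ bounded and $s\to0$, the objects $g_K,\Theta,T,s\xi,z,d\log s$ converge smoothly, on balls of any fixed radius, to those of the flat model
$$
g_0=-2\,du\,dr+r^2|dy|^2,\qquad r>0,\ y\in\R^2,\qquad z=2ru .
$$
In the model, $\xi=-\nabla r$ is parallel and null, $\nabla^2z=-2g_0$ and $\la\nabla z,\nabla z\ra=-4z$. The sets $\{|z|\le C\}$ are compact modulo the symmetries of the model.
\end{lma}

\begin{proof}
Around such a point $p$, dilate $u-\sigma$, $s$ and $\by-\by(p)$ by $1/s(p)$. The limit metric is $s^{-2}$ times a constant metric satisfying \eqref{e-scri}. Replacing $\by$ by linear combinations $y$ of $\by$ and $s$ turns it into $s^{-2}(2\,du\,ds+|dy|^2)=g_0$, and does not affect $u$, $s$ or $\xi$. With $x=ry$ and $U=u+r|y|^2/2$ we get $g_0=-2\,dU\,dr+|dx|^2$ and $z=2Ur-|x|^2$. The symmetries are the translations of $y$ and the dilations of $(u,s,y)$.
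\end{proof}

\begin{lma}\label{l-graph}
Let $\Sigma\subset\{r\ge r_1\}\subset\cK$ be a connected closed spacelike hypersurface on which $r$ is bounded wherever $v$ is bounded. Then $\Sigma$ is an acausal graph $r=r(v,\by)$ over $\R\times\mS^2$, and $I^+(\Sigma)=\{r<r(v,\by)\}$.
\end{lma}

\begin{proof}
The lines on which $(v,\by)$ is constant are null, and $r$ decreases along them to the future. So the projection of $\Sigma$ to $\R\times\mS^2$ is a proper local diffeomorphism, hence a diffeomorphism. Future causal curves can cross the graph only in the direction of decreasing $r-r(v,\by)$. Finally, $J^+(\Sigma)\setminus\Sigma=I^+(\Sigma)$ because $\Sigma$ is spacelike and acausal.
\end{proof}

In particular, cylinders and trumpets are acausal graphs. On a trumpet $\tau$ is bounded above, since it cannot meet the ingoing null rays which start above its part near $\cI^+$.

\subsection{Kerr ends}
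Near $\cI^+$, condition \eqref{e-decay} says that the components of $s^2(g-g_K)$ in the coordinates $(u,s,\by)$ tend to zero, together with their derivatives by $\p_u$, $s\p_s$ and $s\p_\by$. So radiation and logarithmic terms are allowed. Lemma \ref{l-model} holds with $g$ in place of $g_K$, uniformly in $\sigma$.

Assume (H1)--(H3). After increasing $R$, we may suppose that in each end $\tau$ is a time function for $g$, $T$ is uniformly timelike, and $\Omega\subset\{r\ge m\}$. Extend $T$ to a timelike field on $M$ and $\Theta$ to a Riemannian metric. Then $\nu\asymp|\bn|$ on $\Omega$. We use two causal facts.
\begin{enumerate}
\item[(C1)] If $K$ is compact, so is $J^-(K)\cap J^+(\Sigma_0)$. This follows from $J^+(\Sigma_0)=D^+(\Sigma_0)$; see \cite[Chapter 14]{ONeill}. As a consequence, $\Omega$ is closed and $\p I^+(B)=B$.
\item[(C2)] A future causal curve which ends in $\Omega$, and which reaches the part $\{\tau>R,\ r\ge m\}$ of an end, stays in that part. Indeed $\tau$ increases along it, and it cannot cross $B$.
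\end{enumerate}

\subsection{Standard tools}
Let $d$ be the Lorentzian distance. The next lemma is the argument of Hawking's theorem and of Brill and Flaherty \cite{BF}. It applies to $M$ and to $\cK$, which is also globally hyperbolic.

\begin{lma}\label{l-distance}
Let $\Sigma,\Sigma'$ be CMC surfaces.
\begin{enumerate}
\item[(i)] If $J^+(p)\cap\Sigma'$ is compact, then $d(p,q)\le1/H$ for all $q\in\Sigma'$.
\item[(ii)] The function $d$ has no positive maximum on $\Sigma\times\Sigma'$.
\end{enumerate}
\end{lma}

\begin{proof}
A positive maximum $\ell$ is realized by a unit timelike geodesic, orthogonal to the surfaces involved. Sum the second variations for three parallel orthonormal normal fields multiplied by a function $\zeta$. Since $\Ric\ge0$ along the geodesic,
$$
H\zeta(\ell)^2-H\zeta(0)^2\le\int_0^\ell\zeta'^2 .
$$
In (i) take $\zeta(x)=x$. In (ii), $\zeta(x)=1+Hx$ gives $H^2\ell+H^3\ell^2\le0$, which is impossible.
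\end{proof}

Let $A(V,W)=\la\nabla_V\bn,W\ra$. The linearization of $\operatorname{tr}A$ under normal variations is
$$
\cJ=\Delta_\Sigma-|A|^2-\Ric(\bn,\bn),\qquad\text{where } |A|^2+\Ric(\bn,\bn)\ge3H^2 .
$$

\begin{lma}\label{l-standard}
Let $\Sigma$ be an achronal CMC surface in $\Omega$, or in $\{r\ge r_1\}\subset\cK$, with $\nu\le\Lambda$.
\begin{enumerate}
\item[(i)] In balls of a fixed radius, $\Sigma$ is the graph of a function with bounded derivatives of all orders. The radius and the bounds depend only on $\Lambda$ and the spacetime. In particular $\Sigma$ is complete with bounded geometry, and sequences of such surfaces subconverge smoothly.
\item[(ii)] Let $g'$ be a metric with bounded derivatives on a uniform neighborhood of $\Sigma$. Suppose $g'-g$ is small in $C^3$, in terms of $\Lambda$ and these bounds. Then there is a unique $C^{2,1/2}$-small normal graph over $\Sigma$ with mean curvature $H$ for $g'$. If $g'$ depends smoothly on a parameter, with uniform bounds, then so does the graph.
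\end{enumerate}
\end{lma}

\begin{proof}
Being closed and achronal, $\Sigma$ is locally a single Lipschitz graph. The bound on $\nu$ makes the mean curvature equation uniformly elliptic. So (i) follows from \cite[Theorem 13.6]{GT} and Schauder estimates. The Omori--Yau principle \cite{Yau} now applies: for a smooth function bounded above there is a maximizing sequence along which the gradient tends to zero and the Laplacian has nonpositive upper limit. It gives $3H^2\sup|\phi|\le\sup|\cJ\phi|$ for bounded $\phi$. By exhaustion and Schauder estimates, $\cJ:C^{2,1/2}\to C^{0,1/2}$ is invertible with a uniform bound. The implicit function theorem gives (ii).
\end{proof}

\section{Estimates on CMC surfaces}\label{s-est}

In this section $\Sigma\subset\Omega$ is an admissible CMC surface meeting $\cI^+$ at time $\sigma\ge0$, and constants do not depend on $\Sigma$ or $\sigma$. We also allow $\Sigma$ to be a trumpet. In that case $\sigma=0$, the end is all of $\{r\ge r_1\}\subset\cK$, and the thresholds $R,\tau_\delta,\tau_1$ for $\tau$ are $-\infty$. The constants are then uniform over the parameters $(\lambda a,\lambda f)$, $0\le\lambda\le1$.

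\subsection{Position}

\begin{lma}\label{l-position}
There are $s_1,C>0$, and for each $\delta>0$ constants $\tau_\delta,L_\delta$, such that in each end:
\begin{enumerate}
\item[(i)] $\tau\le\sigma+C$ on $\Sigma$;
\item[(ii)] $\Sigma\cap\{s\le s_1\}$ is a graph over all of $\{(s,\by):0<s\le s_1\}$, on which $|\tau-\sigma|\le Cs$;
\item[(iii)] $r<r_++\delta$ on $\Sigma\cap\{\tau_\delta\le\tau\le\sigma-L_\delta\}$.
\end{enumerate}
\end{lma}

\begin{proof}
By \eqref{e-scri}, $d\tau(T)/ds(T)\to-2$ as $s\to0$. Choose $s_0$ so that on $\{s\le s_0\}$ this ratio lies in $(-3,-1)$, $\tau=u-s$, and $\xi$ is timelike. Suppose $s(p)\le s_0$ and $\tau(p)+3s(p)<\sigma$. The integral curve of $T$ from $p$ eventually runs below the graph part of $\Sigma$, so $p\in I^-(\Sigma)$. Hence $\tau\ge\sigma-3s$ on $\Sigma\cap\{s\le s_0\}$.

On $\{r_++\delta\le r\le1/s_0\}$ there is a stationary future timelike field for $g_K$ along which $r$ strictly increases. It is timelike for $g$ when $\tau\ge\tau_\delta$, and it carries each point to $\{s=s_0\}$ with a bounded increase of $\tau$. So points with $r\ge r_++\delta$ and $\tau_\delta\le\tau\le\sigma-L_\delta$ lie in $I^-(\Sigma)$. This proves (iii).

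For the upper bounds, let $q\in\Sigma$ lie in the end. Follow $T$ backwards from $q$ for proper time $2/H$, to a point $p$. By \eqref{e-sizes}, $s(p)\asymp s(q)$ and $\tau(q)-\tau(p)\le Cs(q)$. Suppose $\tau(q)>\max(\sigma,R)+Cs(q)$. By (C2), $J^+(p)\cap\Sigma$ lies in the compact set $\Sigma\cap\{\tau\ge\tau(p)\}$. This contradicts Lemma \ref{l-distance}(i). Therefore
\be\label{e-upper}
\tau\le\max(\sigma,R)+Cs\quad\text{on }\Sigma .
\ee
This proves (i), and the bound in (ii) when $\sigma\ge R$.

Now let $\sigma<R$, $s(q)\le s_1$ and $\tau(q)>\sigma+C's(q)$. Here $C'$ is so large that $\tau(p)>\sigma$ and $p\in J^+(\Sigma_0)$. Suppose a causal curve from $p$ to $\Sigma$ leaves $\{s<s_0\}$. By (C2) and \eqref{e-upper}, it does so in a fixed compact set $K=\{s=s_0,\ 0\le\tau\le C\}$. Then $p\in J^-(K)\cap J^+(\Sigma_0)$, which is impossible for small $s_1$ by (C1). So $\tau$ increases along all such curves, and we get the same contradiction as before.

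Finally, the projection of $\Sigma\cap\{s\le s_1\}$ along the timelike field $\xi$ is an injective proper local diffeomorphism, so it is onto.
\end{proof}

\subsection{The tilt factor}
Let $X$ be a future timelike vector field.

\vskip.2cm
{\it Notation}: For a future causal vector $W$, a prime denotes the derivative along the geodesic with initial velocity $W$. Put
$$
E=-\la X,W\ra,\qquad E'=-\la\nabla_WX,W\ra,\qquad E''=-\la\nabla^2_{W,W}X,W\ra,
$$
\be\label{e-Q}
\cQ_X(W)=E''-\frac{E'^2}{2E}=E\Big((\log E)''+\frac12\big((\log E)'\big)^2\Big).
\ee
Note that $\cQ_X=2\sqrt E\,(\sqrt E)''$. We call $X$ \emph{$b$-convex}, $b>0$, if
$$
-\la X,X\ra\ge b|X|^2,\qquad b(|\nabla X|+|\nabla^2X|)\le|X|,\qquad \cQ_X(W)\ge b|X|
$$
for all future null $W$ with $|W|=1$.
\vskip.2cm

If $\psi$ has bounded first and second derivatives and $\e$ is small, then $e^{\e\psi}X$ is $b/2$-convex whenever $X$ is $b$-convex. The basic example, which is Bartnik's choice \cite{B84}, is the following. Let $\vartheta$ have uniformly timelike gradient and bounded first and second derivatives. Then
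\be\label{e-Bartnik}
e^{-\lambda\vartheta}T\ \text{ is $b(\lambda)$-convex for all large }\lambda,
\ee
because the last term of \eqref{e-Q} is of order $\lambda^2$ and the other is $O(\lambda)$.

\begin{lma}\label{l-gradient}
If $\omega=-\la X,\bn\ra$ has a local maximum at a point of $\Sigma$ where $X$ is $b$-convex, then $\nu\le C(b)$ at that point.
\end{lma}

\begin{proof}
Normalize $|X|=1$ at the point, so that $\omega\asymp\nu$, and suppose $\nu$ is large. For an orthonormal frame $e_i$ of $\Sigma$, differentiation and the Codazzi equation give
\begin{align*}
e_i\omega={}&-\la\nabla_{e_i}X,\bn\ra-A(e_i,X^\top),\\
\Delta_\Sigma\omega={}&\big(|A|^2+\Ric(\bn,\bn)\big)\omega-\Ric(\bn,X)-3H\la\nabla_\bn X,\bn\ra\\
&-2\sum A_{ij}\la\nabla_{e_i}X,e_j\ra-\sum\la\nabla^2_{e_i,e_i}X,\bn\ra .
\end{align*}
Take $e_1$ to be the unit vector in the direction of $X^\top=X-\omega\bn$. The length of $X^\top$ is $\omega+O(\nu^{-1})$, so $e_1=-\bn+O(\nu^{-1})$. The vectors $e_2,e_3$ are orthogonal to $X$, so they are bounded.

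Evaluate $E,E',E''$ at $W=\bn$. Then $E=\omega$ and $E'=O(\nu^2)$. The equation $e_1\omega=0$ gives
$$
A_{11}=-E'/E+O(\nu^{-1})=O(\nu).
$$
Using $\sum e_i\otimes e_i=g^{-1}+\bn\otimes\bn$ and $\Ric(\bn,\bn)\ge0$, we get
$$
\Delta_\Sigma\omega\ge\omega|A|^2-C\nu|A|+2A_{11}E'+E''-C\nu^2 .
$$
Since $|A|^2\ge A_{11}^2+\frac12(3H-A_{11})^2$, the number $D=|A|^2-\frac32A_{11}^2+C\nu$ is nonnegative. Moreover $|A|\le C\nu+\sqrt D$ and $\omega D-C\nu\sqrt D\ge-C\nu$. Hence
$$
0\ge\Delta_\Sigma\omega\ge\frac32\frac{E'^2}E-2\frac{E'^2}E+E''-C\nu^2=\cQ_X(\bn)-C\nu^2 .
$$
Now $\cQ_X$ is homogeneous of degree three, and $\bn/|\bn|$ is within $O(\nu^{-2})$ of a null vector. So $\cQ_X(\bn)\ge c\nu^3$, and $\nu$ is bounded.
\end{proof}

We next construct convex fields near $\cI^+$ and near the horizon.

\begin{lma}\label{l-scri}
Given $C_0$, there are $\lambda,\eta,s_1,b>0$ such that $X=s\xi+\eta e^{\lambda z}T$ is $b$-convex on $\{s\le s_1,\ |z|\le C_0\}$.
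\end{lma}

\begin{proof}
By Lemma \ref{l-model} it is enough to show that $\cQ_X>0$ in the model. Write $E=E_0+\eta E_1$, where $E_1$ belongs to $X_1=e^{\lambda z}T$. We have $E_0=r'/r\ge0$ and $r''=0$, so $E_0'=-E_0^2$ and $E_0''=2E_0^3$. By the Cauchy--Schwarz inequality, $E'^2/E\le E_0^3+\eta E_1'^2/E_1$. Therefore
$$
\cQ_X\ge\tfrac32E_0^3+\eta\cQ_{X_1}.
$$
On null vectors $E_0$ vanishes only at multiples of $\xi$, and $\xi z=2r\neq0$. By compactness there is $c>0$ such that each future null $W$ with $|W|=1$ has $E_0\ge c$ or $|z'|\ge c$. By \eqref{e-Q}, we can fix $\lambda$ so large that $\cQ_{X_1}>0$ when $|z'|\ge c$. Then take $\eta$ small.
\end{proof}

Let $\kappa_0>0$ be the surface gravity of the horizon $\{r=r_+\}$.

\begin{lma}\label{l-horizon}
There are $\delta>0$ and a function $q(r)$ with the following property. For each $\alpha>0$ there are $\beta,b>0$ and $\tau_1$ such that, for every function $F(\tau)$ with $0\le F_\tau\le\alpha$ and $0\le F_{\tau\tau}\le\kappa_0^2/2$, the field $X=e^{\beta q-F}T$ is $b$-convex on $\{m\le r\le r_++\delta,\ \tau\ge\tau_1\}$.
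\end{lma}

\begin{proof}
By \eqref{e-decay} it is enough to treat $g_K$. Consider a null geodesic with momentum $p$, and let a dot denote $\rho^2$ times the affine derivative. Hamilton's equations for \eqref{e-Kerr} give
$$
\dot r^2=P^2-\Delta Q,\qquad \ddot r=2rp_vP-(r-m)Q,\qquad |\dot\theta|\le\sqrt Q .
$$
Since $P=\rho^2p_v+a(p_\varphi+ap_v\sin^2\theta)$, we have $|p_v|\le C(|P|+\sqrt Q)$. Also $\rho^4r''=\ddot r-\dot r\,(\rho^2)\dot{}\,/\rho^2$. Hence
$$
-\rho^4r''\ge(r-m)Q-C(|P|+|\dot r|)(|P|+|\dot r|+\sqrt Q).
$$
If $|r-r_+|\le\delta$, then $|P|\le|\dot r|+C\sqrt{\delta Q}$. So for small $\delta$,
$$
-\rho^4r''\ge cQ-C\dot r^2 .
$$
If $m\le r\le r_+-\delta$, then $P^2+|\Delta|Q=\dot r^2$, and the same inequality holds with a larger $C$. Thus for large $k$ the function $q=e^{-kr}$ satisfies
$$
q''\ge c\,(Q+\dot r^2)\quad\text{on }\{m\le r\le r_++\delta\}.
$$
If $Q=\dot r=0$, then $P=p_v=0$, so $p$ is a multiple of $dr$ and $\Delta=0$. Hence $q''>0$, except on the generators of the horizon.

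These generators are orbits of a Killing field $\xi_0=\xi+{\rm const}\cdot\p_\varphi$ with $\nabla_{\xi_0}\xi_0=\kappa_0\xi_0$. Their affine tangent is a constant multiple of $e^{-\kappa_0\tau}\xi_0$. The field $T$ is invariant under $\xi_0$ here. So along a generator, the function $E_T=-\la T,W\ra$ satisfies $\log E_T=-\kappa_0\tau+{\rm const}$, and $\tau''=-\kappa_0\tau'^2$. Therefore
$$
(\log E_T-F)''=(\kappa_0^2+\kappa_0F_\tau-F_{\tau\tau})\tau'^2\ge\tfrac12\kappa_0^2\tau'^2>0 .
$$
The null directions over the region form a compact set modulo translations, and $(F_\tau,F_{\tau\tau})$ ranges over a compact set. So for large $\beta$,
$$
(\log E)''=\beta q''+(\log E_T-F)''\ge c>0
$$
for all null $W$ with $|W|=1$. Now use \eqref{e-Q}.
\end{proof}

\begin{thm}\label{t-est}
The tilt factor of $\Sigma$ is bounded by a constant independent of $\Sigma$ and $\sigma$.
\end{thm}

\begin{proof}
Let $\Lambda=\sup_\Sigma\nu$, which is finite by assumption. We estimate $\nu$ in four regions, allowing small multiples of $\Lambda$ as errors.

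\vskip.1cm
(1) \emph{Near $\cI^+$.} By Lemma \ref{l-position}(ii), $z$ is bounded on $\Sigma\cap\{s\le s_1\}$. Decrease $s_1$ and take $X$ from Lemma \ref{l-scri}. The function $-\la s^\e X,\bn\ra$ tends to zero at $\cI^+$, so it attains its maximum on $\Sigma\cap\{s\le s_1\}$. Apply Lemma \ref{l-gradient} and let $\e\to0$. If $\Sigma'$ denotes $\Sigma$ with the parts $\{s<s_1\}$ removed, we obtain
\be\label{e-step1}
\Lambda\le C_1\big(1+\sup\nolimits_{\Sigma'}\nu\big).
\ee

(2) \emph{On compact sets.} Let $K\subset\Omega$ be compact. Choose a compact connected $K'$ with $K\subset M'=I^-(K')$. The spacetime $M'$ is globally hyperbolic. By \cite{BS}, it carries a smooth function $\vartheta$ with timelike gradient which increases to $+\infty$ along each future inextendible causal curve.

Each set $\{\vartheta\le c\}\cap J^+(\Sigma_0)$ is compact. By (C1), we only need to see that it cannot accumulate at a point $p\in\p M'$. A timelike curve ending at $p$ is inextendible in $M'$, so it contains a point $p'$ with $\vartheta(p')>c$. Then $\vartheta>c$ on $I^+(p')\cap M'$, and $I^+(p')$ is a neighborhood of $p$.

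Let $c=\max_K\vartheta$. Apply \eqref{e-Bartnik} and Lemma \ref{l-gradient} on $\Sigma\cap\{\vartheta\le c+1\}$. For all large $\lambda'$ this gives
\be\label{e-step2}
\sup\nolimits_{\Sigma\cap K}\nu\le C(K,\lambda')+e^{-\lambda'}\Lambda .
\ee

(3) \emph{Near the time of the cut.} By Lemma \ref{l-position}(i), there is $L_1>0$ such that $t\le\sigma+L_1$ on $\Sigma'$ in each end. Let $L>L_\delta$, with $\delta$ as in Lemma \ref{l-horizon}. Consider the compact set
$$
\Sigma\cap\{\tau\ge\sigma-L,\ t\le\sigma+L_1+1\}.
$$
On it $t\ge\sigma-L$. Also $r$ is bounded on it independently of $L$, by Lemma \ref{l-position}(ii) and because $t-\tau\to\infty$ as $r\to\infty$. So if $\sigma-L$ exceeds a fixed constant, \eqref{e-Bartnik} applies to $\vartheta=t$ for all $\lambda\ge\lambda_0$, with $\lambda_0$ independent of $L$. The maximum of $e^{-\lambda t}\nu$ is attained at an interior point, or on $\{\tau=\sigma-L\}$, or on $\{t=\sigma+L_1+1\}$. Hence on $\Sigma'\cap\{\tau\ge\sigma-L\}$,
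\be\label{e-step3}
\nu\le C(\lambda,L)+e^{\lambda(L+L_1)}\sup\nolimits_{\Sigma\cap\{\tau=\sigma-L\}}\nu+e^{-\lambda}\Lambda .
\ee

(4) \emph{Along the horizon.} Given $\alpha$, take $\tau_1$ from Lemma \ref{l-horizon}. Increase it so that it exceeds $R$, $\tau_\delta$ and the constant in (3). Suppose $\sigma-L\ge\tau_1$. By Lemma \ref{l-position}(iii), the compact set $\Sigma\cap\{\tau_1\le\tau\le\sigma-L_\delta\}$ lies in $\{m\le r\le r_++\delta\}$. Choose $F$ as in Lemma \ref{l-horizon}, with $F=0$ for $\tau\le\sigma-L$ and $F\ge\alpha(\tau-\sigma+L)-C(\alpha)$ everywhere. Apply Lemma \ref{l-gradient} to $e^{\beta q-F}\nu$. On $\Sigma\cap\{\tau_1\le\tau\le\sigma-L\}$ we get
\be\label{e-step4}
\nu\le C_2(\alpha)\big(1+\sup\nolimits_{\Sigma\cap\{\tau=\tau_1\}}\nu+e^{-\alpha L}\Lambda\big),
\ee
with $C_2$ independent of $L$. For a trumpet, multiply the field by $e^{\e\tau}$ so that the maximum is attained, and let $\e\to0$. Then \eqref{e-step4} holds on $\{\tau\le-L\}$ without the middle term.

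\vskip.1cm
We now choose the constants, the same for all ends. Fix $\lambda\ge\lambda_0$ with $C_1e^{-\lambda}\le\frac14$. Put $\alpha=\lambda+1$. Then fix $L$ with $C_1C_2(\alpha)e^{\lambda(L+L_1)-\alpha L}\le\frac14$. If $\sigma\ge\tau_1+L$, then \eqref{e-step1}, \eqref{e-step3} and \eqref{e-step4} give
$$
\Lambda\le C\big(1+\sup\nolimits_{\Sigma\cap K}\nu\big)+\tfrac12\Lambda
$$
for a fixed compact set $K$. If $\sigma<\tau_1+L$, then $\Sigma'$ lies in a fixed compact set by Lemma \ref{l-position}(i), and \eqref{e-step1} gives the same inequality. Now \eqref{e-step2} with large $\lambda'$ bounds $\Lambda$. For a trumpet the term with $K$ is absent.
\end{proof}

\begin{cor}\label{c-z}
On $\Sigma$ we have $z\to H^{-2}$ as $s\to0$, uniformly in $\Sigma$ and $\sigma$. That is, \eqref{e-expansion} holds.
\end{cor}

\begin{proof}
Take any sequence of such surfaces, and points on them with $s\to0$. By Theorem \ref{t-est} and Lemmas \ref{l-model}, \ref{l-standard} and \ref{l-position}, a subsequence converges to a complete surface $S$ of mean curvature $H$ in the flat model. It has bounded geometry, and $z$ is bounded on it. On $S$,
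$$
\Delta_Sz=-6+3H\,\bn(z),\qquad \bn(z)^2=4z+|\nabla^Sz|^2 .
$$
The Omori--Yau principle at the infimum of $z$ gives $\inf z\ge H^{-2}$. So $\nabla z$ is timelike, and $\bn(z)>0$ because $\xi z>0$. The same principle at the supremum now gives $\sup z\le H^{-2}$.
\end{proof}

\section{Construction of CMC surfaces}\label{s-cmc}

\begin{proof}[Proof of Theorem \ref{t-Kerr}]
\emph{Existence of a trumpet.} For $a=0$ and $f=0$ there is an explicit one \cite{BCI,MM}. Let $c$ be the maximum of $Hr^3+r^2(2m/r-1)^{1/2}$ on $(0,2m]$. Let $r_Z\in(3m/2,2m)$ be the last point where it is attained. Put
$$
k=Hr-cr^{-2},\qquad N=(1-2m/r+k^2)^{1/2}.
$$
The graph $dr/dv=N(N-k)$, $r>r_Z$, has $\bn(r)=k$, so $\operatorname{div}\bn=r^{-2}\p_r(r^2k)=3H$. Since $N=O(r-r_Z)$, we have $v\to-\infty$ as $r\to r_Z$. Also $du_0/ds=r^2/(N(N+k))\to1/(2H^2)$ as $s\to0$. So a translate of this graph is a trumpet.

Now consider the parameters $(\lambda a,\lambda f)$, $0\le\lambda\le1$. Use the same $r_0,r_1,c_0$ for all $\lambda$, and identify the spacetimes by the coordinates $(\tau,r,\by)$. The metrics $g_\lambda$ are independent of $\tau$, and $s^2g_\lambda$ is smooth in $(\lambda,s,\by)$ up to $s=0$. Suppose $g_\lambda$ has a trumpet. By Theorem \ref{t-est} and Lemma \ref{l-standard}(ii), it can be deformed to a CMC surface for $g_{\lambda'}$ whenever $|\lambda'-\lambda|\le\e$, with $\e$ independent of $\lambda$.

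The new surface has bounded tilt factor, is a graph $\tau=O(s)$ near $\cI^+$, and lies in $\{r\ge r_1\}$. It remains to check that $r\ge m$ on it. Otherwise a limit of its translates touches a level set $r={\rm const}<m$ from the past. That level set then has mean curvature at least $H$ at the point of contact. But for $r_-<r<r_+$, the level sets of $r$ have
$$
\operatorname{div}\bn=\frac{r-m}{\rho\sqrt{-\Delta}}-\frac{r\sqrt{-\Delta}}{\rho^3},
$$
which is negative for $r\le m$. So we reach $\lambda=1$ in finitely many steps.

\emph{The cylinder.} Translate a trumpet so that points with $v\to-\infty$ are brought back to $v=0$. By Lemmas \ref{l-standard}(i) and \ref{l-position}(iii), a subsequence converges to a cylinder. On any cylinder $\sup r<r_+$. Otherwise a limit of its translates would be spacelike and tangent to the null hypersurface $\{r=r_+\}$.

Let $Z\ne Z'$ be cylinders. By Lemma \ref{l-graph} we may assume that $\ell=\sup_{Z\times Z'}d$ is positive. Both lie in a slab $\{m\le r\le r_+-\delta\}$, on which $\nabla r$ is uniformly timelike. So causally related points of the slab have a bounded difference of $v$, and $\ell<\infty$. Translate a maximizing sequence into a compact set and pass to the limit. We get two cylinders on whose product $d$ attains the maximum $\ell$. This contradicts Lemma \ref{l-distance}(ii).

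Hence $Z$ is unique, and so it is invariant under $\xi$ and $\p_\varphi$. This proves (i). It also shows that every trumpet converges smoothly to $Z$ as $v\to-\infty$.

\emph{Uniqueness of the trumpet.} Let $\Gamma,\Gamma'$ be trumpets and let $\eta>0$. Consider pairs $p\in\Gamma_\eta$, $q\in\Gamma'$ with $q\in J^+(p)$. Near $\cI^+$ the surface $\Gamma'$ lies in $I^-(\Gamma_\eta)$, so $r(q)$ is bounded. Then $t(p)\le t(q)\le C$, so $r(p)$ is bounded as well. If $t(p)\to-\infty$, then $p$ lies in a slab as above, and $p$ and $q$ both approach $Z$ with a bounded difference of $v$. Since $Z$ is achronal, $d(p,q)\to0$.

So a positive supremum of $d$ on $\Gamma_\eta\times\Gamma'$ would be attained, which Lemma \ref{l-distance}(ii) forbids. Letting $\eta\to0$, we find that $\Gamma'$ does not meet $I^+(\Gamma)$. By symmetry and Lemma \ref{l-graph}, $\Gamma'=\Gamma$.

\emph{The foliation.} Since $\xi$ is a Killing field, $N=-\la\xi,\bn\ra$ satisfies $\cJ N=0$ on $\Gamma$. It is bounded where $r$ is bounded, and $N\asymp r$ near $\cI^+$. The Omori--Yau principle gives $N\ge0$, and the strong maximum principle gives $N>0$. This means that $\p_vr(v,\by)>0$. So $r(\cdot,\by)$ increases from $r_Z$ to $\infty$, which completes the proof of (ii).
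\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}{\rm(i)}]
Let $Y$ be a future timelike field on $M$ which equals $\chi\xi+(1-\chi)T$ on the part $\{\tau\ge-\frac12\}$ of each end. Here $\chi(r)$ is a cutoff function which equals $1$ for large $r$. Let $\Psi_\lambda$ be the flow of $Y$. By (H2), each point of $J^+(\Sigma_0)$ is $\Psi_\lambda(x)$ for a unique $x\in\Sigma_0$ and $\lambda\ge0$. A spacelike graph $\lambda=w(x)$ over $\Sigma_0$ is acausal, because future causal curves can cross it only upwards.

Suppose $\Sigma_\sigma\subset\Omega\setminus B$ is such a graph, and is an admissible CMC surface meeting $\cI^+$ at time $\sigma$. By \eqref{e-decay}, the metrics $\Psi_\lambda^*g$ depend smoothly on small $\lambda$, with uniform bounds. By Theorem \ref{t-est}, Lemma \ref{l-standard}(ii) applies to them for $|\lambda|\le\e$, with $\e$ independent of $\sigma$. Apply $\Psi_\lambda$ to the resulting normal graphs. We obtain a smooth family $\Sigma_{\sigma+\lambda}$ of CMC surfaces with bounded tilt factor. They are again graphs along $Y$, and $\tau=\sigma+\lambda+O(s)$ on them near $\cI^+$.

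The velocity of this family is $Y$ plus a bounded vector. So its normal speed satisfies
\be\label{e-lapse}
\cJ N=0,\qquad N=-\la Y,\bn\ra+O(1),
\ee
uniformly in $\sigma$. In particular $N\asymp r$ near $\cI^+$, and $N>0$ everywhere by the maximum principle. Thus the graphs move strictly to the future. They cannot reach $B$. Indeed, a first contact would occur in a compact set and from the past, and there the mean curvature of $B$ would be at least $H$.

So the construction can be repeated with the same $\e$. Successive families fit together by the uniqueness in Lemma \ref{l-standard}(ii). We get a foliation defined for all $\sigma\ge0$, with lapse $N$. The bounds and \eqref{e-expansion} follow from Theorem \ref{t-est}, Lemma \ref{l-standard}(i) and Corollary \ref{c-z}.

For uniqueness, let $S$ be an acausal CMC surface meeting $\cI^+$ at time $\sigma>0$, and let $0<\eta<\sigma$. Consider pairs $(p,q)$ with $q\in J^+(p)$, either in $\Sigma_{\sigma+\eta}\times S$ or in $S\times\Sigma_{\sigma-\eta}$. In both cases the second surface lies in the chronological past of the first near $\cI^+$. So $q$ stays in a compact set. Both surfaces lie in $J^+(\Sigma_0)$ outside a compact set, so $p$ also stays in a compact set, by (C1). Lemma \ref{l-distance}(ii) shows that $d=0$ on both products.

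Letting $\eta\to0$, we see that $S\cup\Sigma_\sigma$ is achronal. Hence the two graphs near $\cI^+$ coincide, and $S\cap\Sigma_\sigma$ is open and closed in both surfaces. So $S=\Sigma_\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-local}]
Let $g'=g_K+\chi(\tau)(g-g_K)$ on $\{r\ge r_1\}$, where $\chi=0$ for $\tau\le\tau_1-1$ and $\chi=1$ for $\tau\ge\tau_1$. For large $\tau_1$, Lemma \ref{l-standard}(ii) applies to $\Gamma$ and to all translates of $g'$. It gives a smooth family of CMC surfaces for $g'$, uniformly close to $\Gamma_\sigma$, $\sigma\in\R$.

The Ricci curvature of $g'$ is small, so the potential of $\cJ$ is still at least $2H^2$. The normal speed solves $\cJ N=0$, is bounded below, and tends to $+\infty$ at $\cI^+$. Hence $N>0$, as before. The surfaces are transverse to $\p_r$, so they are graphs $r=r_\sigma(v,\by)$ with $\p_\sigma r_\sigma<0$. As $\sigma$ runs over $\R$, $r_\sigma$ decreases from $\infty$ to a limit close to $r_Z<r_+$.
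\end{proof}

\begin{rem}
The two-ended Kerr spacetime satisfies (H1)--(H3), with $B=\{r=m\}$ and with any smooth functions $f$ at the two ends, once the origin of time is moved far enough to the future. The trumpets of the two exterior regions share the cylinder $Z$. Their late translates are both close to $Z$ along a long stretch, and can be patched there. The proof of Lemma \ref{l-standard}(ii) corrects the patched surface to a CMC surface $\Sigma_0$. It is acausal because the spacetime is simply connected \cite[Corollary 14.46]{ONeill}. It satisfies $J^+(\Sigma_0)=D^+(\Sigma_0)$ because it lies to the future of a Cauchy surface.
\end{rem}

\section{Behavior at late time}\label{s-late}

\begin{proof}[Proof of Theorem \ref{t-main}{\rm(ii)}]
Let $p_k\in\Sigma_{\sigma_k}$ lie in one end, with $\tau(p_k)\to\infty$. We claim that the distance from $p_k$ to $\Gamma_{\sigma_k}$ tends to zero. After passing to a subsequence, Lemma \ref{l-position} leaves three cases.

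Suppose $r(p_k)\to\infty$. Near $\cI^+$, both surfaces are graphs $u=\sigma_k+sz/2$, and $z\to H^{-2}$ on both by Corollary \ref{c-z}. Since $|\xi|\asymp r$, the claim follows.

Suppose $r(p_k)$ and $\sigma_k-\tau(p_k)$ are bounded. Translate by $-\sigma_k$. The metrics converge to $g_K$. By Theorem \ref{t-est}, the surfaces subconverge smoothly to a closed achronal hypersurface of mean curvature $H$ in $\{r\ge m\}$, with bounded tilt factor. By Lemma \ref{l-position}(ii), it is a graph $\tau=O(s)$ near $\cI^+$. Each of its components is a graph as in Lemma \ref{l-graph}, so there is only one. Thus it is a trumpet, and it equals $\Gamma$ by Theorem \ref{t-Kerr}.

Suppose $\sigma_k-\tau(p_k)\to\infty$. Translate by $-\tau(p_k)$. By Lemma \ref{l-position}(iii), the limit lies in $\{m\le r\le r_+\}$. So it is the cylinder $Z$, which is also the limit of the translates of $\Gamma_{\sigma_k}$. This proves the claim.

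Both families of surfaces have uniformly bounded geometry and are achronal. So for large $\tau_*$, $\Sigma_\sigma\cap\{\tau\ge\tau_*\}$ is a normal graph over part of $\Gamma_\sigma$. By interpolation, $\phi_\sigma$ and all its derivatives tend to zero as $\tau\to\infty$, uniformly in $\sigma$. Since $\Sigma_\sigma$ is closed and has no boundary, for large $\sigma$ the domain of $\phi_\sigma$ contains the connected set $\Gamma_\sigma\cap\{\tau\ge\tau_*+1\}$.

Now assume the rate $O(\tau^{-p})$. Then the mean curvature of $\Sigma_\sigma$ for $g_K$ is $H+O(\tau^{-p})$. Subtracting the equation of $\Gamma_\sigma$, we get a linear equation
$$
a^{ij}\nabla_i\nabla_j\phi_\sigma+b^i\nabla_i\phi_\sigma-c\,\phi_\sigma=O(\tau^{-p}).
$$
Its coefficients are close to those of $\cJ$, so $c\ge2H^2$. The first two derivatives of $\tau^{-p}$ are $O(\tau^{-p-1})$. Hence, after increasing $\tau_*$, the functions $\pm C\tau^{-p}$ are barriers for a constant $C$ independent of $\sigma$. Since $\phi_\sigma\to0$ at $\cI^+$, the maximum principle gives $|\phi_\sigma|\le C\tau^{-p}$.
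\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}{\rm(iii)}]
Let $U$ be the union of the leaves. They are increasing acausal graphs along $Y$. So $U$ is open in $J^+(\Sigma_0)$, and $J^-(U)\cap J^+(\Sigma_0)=U$. Let $\Sigma_\infty\subset\Omega$ be the boundary of $U$ in $J^+(\Sigma_0)$. By monotonicity, it is the limit of $\Sigma_\sigma$ as $\sigma\to\infty$. By Theorem \ref{t-est} and Lemma \ref{l-standard}(i), the convergence is smooth, and $\Sigma_\infty$ is a complete spacelike hypersurface of mean curvature $H$. By (ii), its part in each end is asymptotic to $Z$.

For fixed large $\tau_2$ and $\sigma\to\infty$, the part $\{\tau>\tau_2\}$ of $\Sigma_\sigma$ in each end is attached to the rest along a single sphere, again by (ii). So the rest is connected, and it lies in a fixed compact set. Hence $\Sigma_\infty$ is connected. The flow line of $Y$ from $\Sigma_0$ to a point outside $U$ must meet $\Sigma_\infty$. Therefore $U=J^+(\Sigma_0)\setminus J^+(\Sigma_\infty)$.

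By Lemma \ref{l-position}(ii), $U$ contains all points of $J^+(\Sigma_0)$ with $s\le s_1$. So it contains every causal curve in $J^+(\Sigma_0)$ which goes to $r=\infty$. On the other hand, let $p\in\Sigma_\infty$. Since $\Sigma_\infty$ is spacelike, every future inextendible causal curve starting near $p$ leaves $U$ in a small neighborhood of $p$. So $p$ is not in the closure of the exterior. Hence $U$ contains the part of the event horizon in $J^+(\Sigma_0)$ as well.
\end{proof}

It remains to study the lapse. Use $(v,\by)$ as coordinates on $Z$. For $k\in\R$, the map $\psi\mapsto e^{-kv}\cJ(e^{kv}\psi)$ is an elliptic operator on $\mS^2$. Let $\mu(k)$ be its principal eigenvalue. This is the unique number for which there is a positive function $G_k=e^{kv}\psi_k(\by)$ with $\cJ G_k=\mu(k)G_k$.

\begin{lma}\label{l-kappa}
There is $\kappa>0$ such that $\mu<0$ on $[0,\kappa)$, $\mu(\kappa)=0$, and $\mu>0$ on $(\kappa,\infty)$.
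\end{lma}

\begin{proof}
At a maximum of $\psi_0$ we find $\mu(0)\le-3H^2$. For $0<x<1$, the function $G=G_k^{1-x}G_l^x$ satisfies $\cJ G\le((1-x)\mu(k)+x\mu(l))G$. So $\mu$ is convex. Next,
$$
\mu(k)=\Delta_Z\log G_k+|\nabla\log G_k|^2-|A|^2 .
$$
The field $\nabla\log G_k$ is invariant under translations, and $\xi\log G_k=k$. Integrating over $Z\cap\{0\le v\le1\}$ gives $\mu(k)\ge ck^2-C$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}{\rm(iv)}]
The first assertion is Lemma \ref{l-kappa}. Let $0<k<\kappa<l$, where $\kappa$ is now the least exponent among the ends. Regard $G_k,G_l$ as functions of $(v,\by)$ in each end. By (ii) and Theorem \ref{t-Kerr}, we can fix $\tau_2$ and $L$ so that the neck
$$
\Sigma_\sigma\cap\{\tau_2\le\tau\le\sigma-L\}
$$
is as close to $Z$ as we like. We can therefore arrange that $\cJ G_k<0$ on every neck, and that $\cJ G_l>0$ on the neck of an end with exponent $\kappa$.

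By \eqref{e-lapse}, $N\le C$ on $\{\tau=\sigma-L\}$, and $N\ge1$ where $r$ is large. By (ii) and the Harnack inequality, $N\asymp1$ on $\{\tau=\sigma-L\}$, uniformly for large $\sigma$.

Let $\chi(\tau)$ vanish for $\tau\le\tau_2$ and equal $1$ for $\tau\ge\tau_2+1$. Put $G=C_0+\chi G_k$ in each end, and $G=C_0$ elsewhere. Since $\cJ1\le-3H^2$, we can choose $C_0$ independent of $\sigma$ so that $\cJ G<0$ on $\Sigma_\sigma$ with the parts $\{\tau>\sigma-L\}$ removed. On the boundary of this compact set $G\ge ce^{k\sigma}$. The maximum principle gives
$$
N\le Ce^{-k\sigma}G .
$$
So $N\le Ce^{-k\sigma}$ on each compact subset of $M$.

For the lower bound, work in an end with exponent $\kappa$. Choose a constant $C_3$ with $G_l\le C_3$ on $\{\tau=\tau_2\}$. Then $\cJ(G_l-C_3)>0$ on the neck, and $G_l\le Ce^{l\sigma}$ on $\{\tau=\sigma-L\}$. Hence on the neck
$$
N\ge ce^{-l\sigma}(G_l-C_3).
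$$
Thus $N\ge ce^{-l\sigma}$ on $\{\tau=\tau_3\}$ for a fixed large $\tau_3$. The leaves converge smoothly to the connected surface $\Sigma_\infty$. So the Harnack inequality extends this bound to every compact set. Letting $k$ and $l$ tend to $\kappa$ completes the proof.
\end{proof}

\begin{rem}
For $a=0$ the metric of $Z$ is $(2m/r_Z-1)\,dv^2+r_Z^2g_{\mS^2}$, so $\kappa^2=(2m/r_Z-1)|A|^2$. As $H\to0$ we have $r_Z\to3m/2$ and $|A|^2\to8/(9m^2)$. Thus $\kappa\to4/(3\sqrt6\,m)$, which is the exponent found in \cite{BM} for the maximal slicing of the Schwarzschild spacetime.
\end{rem}

\end{document}
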